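# The graceful tree conjecture for large trees of polynomially bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are absolute constants $c,\varepsilon>0$ such that every sufficiently large $n$-vertex tree with maximum degree at most $n^c$, or with at most $\varepsilon n$ leaves, is graceful. In particular, almost all trees are graceful.

## 1. Introduction

A *graceful labelling* of an $n$-vertex tree is a bijection $f$ from its vertices to $\{0,\dots,n-1\}$ whose edge differences $|f(u)-f(v)|$ are exactly $1,\dots,n-1$. The graceful tree conjecture of Ringel, Kotzig and Rosa [15] says that every tree has one. It was proposed as a route to Ringel's decomposition conjecture, which it implies.

Montgomery, Pokrovskiy and Sudakov [9] used rainbow trees to prove asymptotic forms of Ringel's conjecture and of the harmonious labelling conjecture. Ringel's conjecture was later proved for large trees [10, 6]. Müyesser and Pokrovskiy [12] proved the harmonious conjecture for large trees of bounded degree.

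For graceful labellings, the best general results are approximate.

- Adamaszek, Allen, Grosu and Hladký [1] obtained distinct differences using $(1+\gamma)n$ labels, for trees of maximum degree at most $c_\gamma n/\log n$.
- Letzter, Pokrovskiy and Williams [7] showed that every tree has a bijective labelling with $(1-o(1))n$ distinct differences.

Exact results concern special families, such as caterpillars, trees of diameter at most five and trees with at most 35 vertices; see [4]. They do not cover all large trees of maximum degree three. Full proofs have been claimed in preprints, but the recent literature treats the conjecture as open [7, 13].

**Theorem 1.** *There are absolute constants $c,\varepsilon>0$ and $n_0$ such that a tree on $n\ge n_0$ vertices is graceful if*

*(a) it has at most $\varepsilon n$ leaves, or*

*(b) its maximum degree is at most $n^c$.*

A uniformly random labelled tree has maximum degree $O(\log n)$ with high probability. Hence:

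**Corollary 2.** *Almost all trees are graceful. For each $\Delta$, all but finitely many trees of maximum degree at most $\Delta$ are graceful.*

We do not prove the whole conjecture. Small trees remain, as do trees with both linearly many leaves and a vertex of degree above $n^c$.

**Quoted tools.** We use the inequalities of Chernoff, Hoeffding and McDiarmid, and the following three results.

- **Rainbow trees** [9]. For $\eta>0$ and large $s$, every properly edge-coloured $K_s$ contains a rainbow copy of every tree on at most $(1-\eta)s$ vertices.
- **Molloy–Reed** ([8]; see also [3]). For large $D$, the edges of a 3-uniform hypergraph with degrees at most $D$ and codegrees at most $D^{1/2}$ split into at most $D+D^{0.9}$ matchings.
- **Batcher** [2]. There is a sorting network on $r$ inputs with $O(r\log^2r)$ comparators.

**Outline and credit.** Section 2 proves an interval analogue of the random Hall–Paige theorem of [11]. It uses absorption [14] and the idea of regularity boosting [5]; zero-sum absorbers and sorting networks both occur in [11].

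Section 3 treats trees with few leaves. After one side of the tree is labelled, most remaining vertices need two consecutive differences. This gives an additive matching problem, which we solve in a sequence of windows.

Section 4 treats trees with many leaves. We cover the largest differences by a variant of Rosa's zigzag labelling, label most of the tree using [9], and finish with leaves. Splitting a tree into many copies of one forest is an idea used in [7].

Notation is local to each section. We write $x_+=\max(x,0)$, and $a\ll b$ means that $a$ is sufficiently small in terms of $b$.

## 2. Zero-sum matchings in intervals

A *system* $X=(X_1,X_2,X_3)$ consists of three finite multisets of integers, its *classes*. Repeated copies, and members of different classes, count as different elements. A *triple* has one element from each class and sum zero. A *matching* is a set of disjoint triples. A system is *admissible* if its classes have equal size and its elements sum to zero.

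A multiset $Y$ with multiplicity function $1_Y$ is *uniform with density $\pi$* at scale $N$ if $1_Y\le N^{0.01}$ and
$$\Big|\sum_{x\in I}(1_Y(x)-\pi(x))e^{itx}\Big|\le N^{0.8}$$
for every interval $I$ and real $t$. "Density $d$ on $I$" means $\pi=d1_I$. By Parseval,
$$\|g*(1_Y-\pi)\|_2\le N^{0.8}\|g\|_2. \tag{1}$$
By partial summation, (1) remains true up to a constant if $1_Y-\pi$ is multiplied by a bounded function of bounded variation.

**Lemma 3.** *There is an absolute $\varepsilon_0>0$ such that the following holds for fixed $d\in(0,1]$ and large $N$. Let the classes of $Y$ be uniform with density $d$ on $[-N,N]$. If an admissible system $X$ is obtained from $Y$ by deleting at most $\varepsilon_0dN$ elements, then $X$ has a matching covering all but $N^{0.96}$ elements.*

*Proof.* On the hexagon $\{x\in[-1,1]^3:\sum x_i=0\}$ put $\kappa=\max|x_i|=\frac12\sum|x_i|$, and put $\kappa=0$ elsewhere. Its marginals equal 1, since for $0\le x\le1$,
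$$\int\kappa(x,y,-x-y)\,dy=x^2+2\int_x^1t\,dt=1.$$
For three signed measures or functions $\mu=(\mu_1,\mu_2,\mu_3)$ on $[-1,1]$, define
$$(\mathcal K\mu)_i(x)=\sum_{j\ne i}\int\kappa(x,y,-x-y)\,d\mu_j(y).$$
The supremum and variation of $\mathcal K\mu$ are $O(\|\mu\|_1)$. On $L^2$, the operator $\mathcal K$ is compact and self-adjoint, and
$$\langle s+\mathcal Ks,s\rangle=\int\kappa\,\big(s_1(x_1)+s_2(x_2)+s_3(x_3)\big)^2dx_1dx_2.$$
Taking mixed distributional derivatives shows that the kernel of $1+\mathcal K$ consists of the functions $\ell_i(x)=\lambda x+c_i$ with $\sum c_i=0$. By the Fredholm alternative, $1+\mathcal K$ has a bounded inverse on the orthogonal complement of this kernel.

Give each triple $e$ of $Y$ the weight $w(e)=\kappa(e/N)/(d^2N)$. For a function $\phi$ on triples, put $\partial\phi(v)=\sum_{e\ni v}w(e)\phi(e)$. For a bounded function $g$ on elements, put $g^+(e)=\sum_{v\in e}g(v)$, and let $\bar g$ give mass $g(v)/(dN)$ to $v/N$. Functions on $[-1,1]$ are evaluated at $v/N$. Write $\approx$ when the absolute differences, summed over the elements, total $O_d(N^{0.9})$. Then
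$$\partial1\approx1,\qquad \partial g^+\approx g+\mathcal K\bar g,\qquad \mathcal K\bar s\approx\mathcal Ks \tag{2}$$
for bounded $s$ of bounded variation. The last statement is partial summation. For the first two, expand $\kappa=\frac12\sum|x_i|$, and in each resulting convolution replace one multiplicity function by its density. By (1) and Cauchy–Schwarz, the total error is $O_d(N^{-1}N^{0.8}N^{1.01})$.

Given $g$, let $\ell$ be the projection of $\mathcal K\bar g$ onto the kernel, and solve $s+\mathcal Ks=\ell-\mathcal K\bar g$ in the orthogonal complement. This equation shows that $s$ has supremum and variation $O(\|g\|_\infty)$. Thus $\mathcal Rg=(g+s)^+$ is linear in $g$, has absolutely bounded norm, and by (2) satisfies $\partial\mathcal Rg\approx g+\ell$.

Let $\chi$ be the indicator of the triples of $X$. Let $X'$ be the set of $v\in X$ with $\partial(1-\chi)(v)\le2\varepsilon_0$. Applying (2) to the indicator of the deleted elements gives $\partial(1-\chi)\approx0$ on $X\setminus X'$. For small $\varepsilon_0$, the contraction principle solves
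$$g=1_{X'}\,\partial\big((1-\chi)(1+\mathcal Rg)\big)$$
with $\|g\|_\infty=O(\varepsilon_0)$. Then $\phi=\chi(1+\mathcal Rg)$ takes values in $[0,2]$, and $\partial\phi\approx1+\ell$ on $X$.

Now $\ell$ sums to zero on each triple, and on $X$ by admissibility. Taking the inner product with $\ell$ gives $\sum_X\ell^2=O_d(N^{0.9}\|\ell\|_\infty)$. As $\ell$ is affine, the left side is $\Omega(dN\|\ell\|_\infty^2)$. Hence $\ell\approx0$, and $\partial\phi\approx1$ on $X$.

Scaling down at overloaded elements gives a fractional matching of weight $|X_1|-O_d(N^{0.9})$. Keep each triple with probability $D=N^{1/2}$ times its weight. With high probability, degrees are at most $D+D^{2/3}$, codegrees are at most $\log N$, and $D(|X_1|-O_d(N^{0.9}))$ triples remain. The Molloy–Reed theorem finishes the proof. ∎

Fix an integer $Q$ with $|Q|>N/2$. Let $\mathcal U$ consist of three copies of $[-N,N]$, with $-Q$ removed from the third. A *$d$-random system* $Y\subseteq\mathcal U$ contains each element with probability $d$. The choices are independent, except that for each $x$ the events $x\in Y_1$ and $Q-x\in Y_2$ may depend on each other.

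**Lemma 4.** *For each $d>0$ there is $\varepsilon_1>0$ such that, for large $N$, a $d$-random system $Y$ has the following property with probability at least $1-e^{-N^{0.1}}$. After any $\varepsilon_1N$ elements are deleted, $Y$ contains an admissible system $W$ of at most $N^{0.99}$ elements such that $W\sqcup S$ has a perfect matching for every admissible $S$ of at most $N^{0.96}$ elements with values in $\mathcal U$.*

*Proof.* Suppose a configuration of bounded size has $\Omega(N)$ disjoint copies in $\mathcal U$, none containing a dependent pair. Pass to a linear number of independent copies and apply Chernoff's inequality. Except with probability $e^{-\Omega_d(N)}$, there are $\Omega_d(N)$ disjoint copies in $Y$. We use only $N^{O(1)}$ kinds of configuration below. So for small $\varepsilon_1$, all choices can be made disjointly in $Y$, avoiding the deleted elements. Let $\eta$ be a small absolute constant.

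*Step 1: bounded sets.* Let $S$ be admissible, with $O(1)$ elements of size $O(\eta N)$. We find a *gadget*: a bounded system that has a perfect matching both with and without $S$.

By partitioning $S$, assume it has no proper nonempty admissible subsystem. List its classes as $(a_i),(b_i),(c_i)$, with $i$ modulo $m$. Choose $u_1,y_1,\dots,y_m$ in $[-N/100,N/100]$ and set
$$u_{i+1}=u_i+a_i+b_i+c_i,\quad x_i=-b_i-u_i,\quad z_i=-a_i-y_i,$$
$$y_i'=-x_i-z_i,\quad x_i'=-c_i-y_i'.$$
The two matchings are
$$\{(a_i,y_i,z_i),(x_i,b_i,u_i),(x_i',y_i',c_i)\}_i\quad\text{and}\quad\{(x_i,y_i',z_i),(x_i',y_i,u_{i+1})\}_i.$$
An equality $u_i=u_j$ or $x_i=x_j$ with $i\ne j$ would give a smaller admissible subsystem. Any other coincidence within a class, or the use of any specified element, excludes an $O(1/N)$ fraction of the choices. So there are $\Omega(N)$ disjoint gadgets, all within $[-N/4,N/4]$.

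*Step 2: a reservoir.* Each $s\in\mathcal U$ lies in $\Omega_d(N)$ triples whose other elements are undeleted, belong to $Y$, and are within $\eta N$ of $-s/2$. Sample the undeleted elements with probability $N^{-0.015}$. This gives a reservoir of size $O(N^{0.985})$ that completes every $s$ in $\Omega_d(N^{0.97})$ disjoint ways.

Give each reservoir element $s$ two private children that form such a triple with $s$. Repeat for the children, to a fixed odd depth $h$ with $2^{-h}\le\eta$. Let $W_1$ be the union of these binary trees and $R$ its bottom level. Elements of $R$ have size at most $3\eta N$. Since $h$ is odd, $W_1$ has a perfect matching.

Given $S$ as in the lemma, cover it greedily using the reservoir. Then go down the trees, matching each uncovered element with its children. What remains is an admissible $R'\subseteq R$. It therefore suffices to find $W_0$ such that $W_0\cup R'$ has a perfect matching for every admissible $R'\subseteq R$.

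*Step 3: an adding circuit.* Give an element $s$ of class $i$ the *value* $(s,e_i)$ in $\mathbb Z\times(\mathbb Z^3/\mathbb Z(1,1,1))$. A system is admissible exactly when its total value is zero. We build a circuit whose wires have fixed values and are on or off. The input $s\in R$ is on when $s\in R'$. Every gate will conserve the total value of its wires that are on.

Let $2^L$ be the least power of two above $3\eta N$. A chain of gates splits each input into $(0,e_i)$ and the nonzero terms of
$$s=-b2^L+\sum_{j<L}b_j2^j,\qquad b,b_j\in\{0,1\}.$$
For $j=0,\dots,L-1$, pass all wires of value $(2^j,0)$ through a sorting network, so that those which are on come first. Merge consecutive pairs of outputs into wires of value $(2^{j+1},0)$. Since $R'$ sums to zero, an even number are on at each level, so merging conserves value.

Finally, sort the wires of each of the values $(\pm2^L,0)$ and cancel corresponding outputs. Do the same for the three values $(0,e_i)$. Surplus outputs are never on, and end at gates of their own. There are $O(|R|\log^3N)$ gates, each with boundedly many wires.

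Represent each internal wire by disjoint sets $U^0,U^1$, with the value of $U^1$ minus that of $U^0$ equal to the wire's value. For $(r,0)$ use $\{u\},\{u+r\}$ in class 1, omitting wires with $r=0$. For $(0,e_i)$ use $\{u\},\{u',u-u'\}$ in class $i$. When the wire is off, its head receives $U^0$ and its tail receives $U^1$. When it is on, they exchange sets. An input gate also receives $s$ if $s\in R'$.

Give each gate a private bounded set that makes its collection admissible when everything is off. All these elements can be chosen of size $O(\eta N)$. By conservation, each gate's collection is admissible for every admissible $R'$. Add a gadget for each admissible collection of each gate. These sets together form $W_0$. ∎

**Corollary 5.** *For each $d>0$ there is $\varepsilon_2>0$ such that, for large $N$ and with probability at least $1-2e^{-N^{0.1}}$, every admissible $X\subseteq\mathcal U$ differing from a $d$-random system $Y$ in at most $\varepsilon_2N$ elements has a perfect matching.*

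*Proof.* The classes of $Y$ are uniform, by Hoeffding's inequality and a union bound over intervals and a net of frequencies. Cover $X\setminus Y$ greedily with triples from Step 2. Set aside $W$ from Lemma 4, apply Lemma 3 to the rest, and absorb the leftover. ∎

**Lemma 6.** *At scale $n$, let $R$ be uniform with density $r$ on an interval $I$, and let $P$ be uniform with density $\pi$, where $|R|,|P|=O(n)$. Let $R'\subseteq R$ and $P'\subseteq P$. For all but $n^{0.7}$ integers $u$, the number of solutions of $y+p=u$ with $y\in R\setminus R'$ and $p\in P\setminus P'$ is at least*
$$\sum_{y\in R\setminus R'}\pi(u-y)-r\,|P'\cap(u-I)|-n^{0.96}.$$

*Proof.* The count is at least $1_{R\setminus R'}*1_P-1_R*1_{P'}$. Replace $1_P$ and $1_R$ by their densities. By (1), the squared errors sum to $O(n^{2.61})$. ∎

## 3. Trees with few leaves

Call an edge of $T$ *marked* if it has an end of degree other than 2. Let $k$ be the number of marked edges, and put $\Lambda=(n-1)/k$. Since $k$ is less than four times the number of leaves, Theorem 1(a) follows from the next statement.

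**Proposition 7.** *If $\Lambda$ is sufficiently large, then $T$ is graceful.*

Fix $1/\Lambda\ll\theta\ll\zeta\ll\sigma\ll1$. Implied constants are absolute unless subscripted. Let $(A,B)$ be the bipartition of $T$, with a leaf in $B$. Put
$$d=\lfloor\sqrt\Lambda/4\rfloor,\quad h=d^2+4d,\quad e=n\bmod2,\quad H=4h+2e.$$

### 3.1 Ordering the tree

We order the vertices as $v_0,\dots,v_{n-1}$ so that each vertex after $v_0$ has exactly one earlier neighbour, its parent. An edge $v_sv_t$ with $s<t-1$ is a *break*. Define
$$\varphi_x(a,b)=(2x-a-b)_+-2(x-b)_+,\qquad \Phi_0(x)=\sum_{\text{breaks }v_sv_t}\varphi_x(s/2,t/2).$$
For $a\le b$, the function $\varphi_x(a,b)$ is nonnegative and nondecreasing in $x$, and equals $b-a$ for $x\ge b$.

**Lemma 8.** *There is such an ordering with the following properties.*

1. *$v_{H+1}v_0v_1\dots v_H$ is a path of degree-2 vertices, and $v_0\in A$ exactly when $e=0$.*
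2. *For $x\ge h$, the first $x$ vertices span $O(x/\Lambda)$ breaks and include $O(x/\Lambda)$ vertices of degree other than 2.*
3. *$\Phi_0(x)=\Theta(x^2/\Lambda)$ for $1.5h\le x\le n/2$.*

*Proof.* Walk around $T$, traversing each edge twice. Start where the partial sums of $1_{\text{marked}}-1/\Lambda$ are largest. Then every initial segment of length $j$ has at most $j/\Lambda$ marked steps, and every final segment of length $j$ has at least $j/\Lambda$. The first $\lceil\Lambda\rceil-1$ steps form a path $T_0$ of degree-2 vertices. Choose the path in property 1 in its interior.

Let $q=1000$ and $i\ge1$. If $q^i>k$, put $T_i=T$. Otherwise take the subtree spanned by the first $\lceil q^i\Lambda\rceil$ steps and the shortest final segment with $q^i$ marked steps. Add at most two edges at each of its vertices of $T$-degree at least 3, so that these have degree at least 3. Let $T_i$ be the union of the result with $T_{i-1}$.

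In this case $q^i\Lambda/2\le|T_i|\le3q^i\Lambda$, and $T_i$ has at most $10q^i$ marked edges. At least $q^i/2$ edges have an end whose degree in $T_i$ is not 2. So $T_i$ has between $q^i/8$ and $10q^i+2$ leaves.

Let $U_i$ consist of $T_{i-2}$ and the non-leaves of $T_i$, where $T_{-1}=T_0$. After $v_{H+1}$, exhaust $U_1,U_2,\dots$ in turn. Always continue with a child of the last vertex if it has one in the current $U_i$. Each new break follows a leaf of $U_i$, which proves property 2. Only breaks with $t\le4x$ contribute to $\Phi_0(x)$, so the upper bound in property 3 follows.

Suppose $q^{i+1}\le k$. At least $q^i/10$ leaves of $T_i$ lie outside $T_{i-1}$. From the parent of each, descend through it to a leaf of $T_{i+1}$. These paths are edge-disjoint, start in $U_i$, and end in $U_{i+3}\setminus U_{i+1}$. Along each, the sum of $t-s$ is at least $|U_{i+1}|-|U_i|\ge300q^i\Lambda$. Edges other than breaks contribute at most $|T_{i+1}|\le3q^{2i}\Lambda$ in total.

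Hence $\Phi_0(x)\ge q^{2i}\Lambda$ whenever $3q^{i+3}\Lambda\le2x\le n$. For $x=O(\Lambda)$, the break $v_0v_{H+1}$ alone gives the lower bound. ∎

Put $M(x)=\sqrt{2\Phi_0(x)}$ and $M=M(n/2)$. Then $M(x)=\Theta(x/\sqrt\Lambda)$, and $M(x)$ is $O(\Lambda^{-1/2})$-Lipschitz. It will be the window length at $x$. Note that $M^2=\Theta(kn)$ and $|A|=n/2+O(k)$.

### 3.2 Labelling one side

Let $G=2\lfloor\sigma M/2\rfloor$, $a_*=|A|+G$ and $b_*=n-a_*$. Choose $G$ *spare labels* in $[a_*-21M,a_*-20M]$ so that half are even, no two are consecutive, and each positive difference occurs at most $G/10$ times. Trimming a random set of density $2\sigma$ achieves this.

The other labels in $[0,a_*)$ have sum $\binom{|A|}2+\Sigma$, where $19GM\le\Sigma\le21GM$. Put
$$m=\big\lfloor\tfrac12\sqrt{M^2-4\Sigma}\big\rfloor=(\tfrac12-O(\sigma))M.$$
Cut $[a_*-m,a_*+m)$ into consecutive pairs of equal blocks, of length about $\zeta^2m$. The labels for $A$ are the non-spare labels below $a_*-m$ and the first block of each pair. Their sum exceeds $\binom{|A|}2$ by
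$$\Sigma'=\Sigma+m^2/2+O(\zeta M^2). \tag{3}$$

The *index* of an $A$-vertex is its label. The index of a $B$-vertex is $n-1$ minus its label. So the $B$-indices are $[0,b_*-m)$, alternate blocks of $[b_*-m,b_*+m)$, and $G$ spare indices.

The *colour* of an edge is $n-1$ minus its difference. It equals the sum of the two indices whenever that sum is below $n-1$. We must use each colour $0,\dots,n-2$ once.

The *core* consists of the vertices of degree other than 2, the ends of breaks, and all their neighbours in $A$. It contains $O(x/\Lambda)$ of the first $x\ge h$ vertices. The *range* of $v_t$ is $\frac t2[1+\theta,1+2\theta]$ if $t\le n/2$, and $\frac t2[1-2\theta,1-\theta]$ otherwise. Assign indices as follows.

1. Give $v_0$ index 0 and $v_{H+1}$ index $2h+e$. Give the $A$-vertices before $v_H$ the indices $0,1,2,\dots$.
2. In order, give each other core vertex an index in its range. Keep these indices at least 100 apart, and likewise the resulting colours. Each vertex has at most one labelled neighbour, so only $O(t/\Lambda)$ of its roughly $\theta t/2$ choices are excluded.
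3. Give the remaining $A$-vertices the remaining $A$-indices in increasing order. Then $v_t$ receives $t/2+O(t/\sqrt\Lambda)$.

Each unlabelled vertex $v_t$ now lies in $B$ and has neighbours $v_{t-1},v_{t+1}$. Call it the *slot* $p$ if their indices are $p,p+1$. Call it *wide* if their indices are $u-1,u+1$ for a spare label $u$. Withdraw the name "wide" from at most two vertices, so that each parity of $u$ occurs an even number of times.

Only $O_\zeta(x/\Lambda)$ of the first $x$ vertices are unlabelled and of neither kind. For each of these, its neighbours' indices differ by 2 or by at least 100. Give it an index in its range, at least 100 from the other $B$-indices in use, with both colours at least 100 from all previous colours.

Apart from those of step 1, all colours used so far lie in
$$[\,4h+\theta h/2,\ (1-\theta/3)n\,]. \tag{4}$$
Finally, give each slot $p<h$ the index $p+e$. Together with the edges at $v_0$, these slots use exactly the colours $0,\dots,2h+e$.

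### 3.3 Reducing to dominoes

Partition the colours $2h+e+1,\dots,n-2$ into *dominoes* $\{z,z+1\}$, where $z\equiv e+1\pmod2$. We name a domino by $z$. Slot $p$ with index $y$ covers it if $p+y=z$.

Call a colour *single* if it is unused but its partner is used. A single is *lower* or *upper* according to its place in its domino. Every unlabelled vertex has degree 2, so the number of singles is even. Pair them in increasing order.

We choose *requests*: disjoint pairs of unused colours whose union consists of all singles and some whole dominoes. Let $R$ be an even integer close to $\theta^3\Lambda$, and consider paired singles $c<c'$. If $c'=c+2$, request $\{c,c'\}$. Otherwise $c'-c\ge90$, and we proceed as follows.

- If $c$ is lower, request $\{c,c+2\}$ and replace $c$ by $c+3$.
- If $c'$ is upper, request $\{c'-2,c'\}$ and replace $c'$ by $c'-3$.
- Cut $[c,c']$ into intervals of even size, and request the two ends of each. Use the sizes $R,R,R+2,R+2,\dots,R+198,R+198$ as often as they fit. Then use $R,R$ as often as possible, then two equal sizes, and then one size 2 if needed. Each such group of requests is a *batch*.

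Modulo 2, the number of requests of difference 2 is the number of pairs of singles plus the number of lower singles. We make it even by first changing the index of a leaf in $B$ by one, if necessary.

About once every $\theta^2\Lambda$ colours in (4), split two consecutive untouched dominoes into two further requests of difference 2. Pair all requests of difference 2 in increasing order, and call these pairs batches too. Every batch spans $O(\theta^2\Lambda)$ colours.

To satisfy a batch with colours near $2x$, choose an interval of $R+202$ consecutive unlabelled slots within $\theta^2x$ of $x$, disjoint from the intervals of earlier batches. These slots lie on a path. Reverse the $A$-indices $i,\dots,j$ inside this path. Two $B$-vertices now have neighbour indices $(i-1,j)$ and $(i,j+1)$, each with difference $j-i+1$, and all others remain slots. Concentric reversals therefore produce all differences in the batch. Give these $B$-vertices the indices that cover the requests.

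The new indices are distinct in a long batch, because its requests start at least $R$ apart. In a batch of two, at least one of the two assignments gives distinct indices.

There are about $2\theta^2x$ positions for the interval. Earlier long batches exclude fewer than $\theta^2x/2$, since each spans at least $200R$ colours. Other batches and missing slots exclude $O_\zeta(\theta^3x)$. Used $B$-indices exclude $O(x/R)$. So a position is always available.

No singles remain. Let $P,Y,Z$ be the sets of remaining slots, $B$-indices and dominoes. Apart from the initial ones and the gaps prescribed in Section 3.2, only $O(x/R)\le\zeta M(x)$ slots or indices below $x$, or dominoes below $2x$, are missing.

For integer $x$, put
$$\Phi(x)=\sum_{p\in P}\big[(x-p)_++(x-p-1)_+\big]+2\sum_{y\in Y}(x-y)_+-\sum_{c\text{ unused}}(2x-c)_+ .$$
We claim that for $1.5h\le x<a_*-21M$,
$$\Phi(x)=(\tfrac12+O(\sigma))M(x)^2. \tag{5}$$

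Extend the indexing arbitrarily to a full indexing $f$. Then $2\sum_v(x-f(v))_+-\sum_{c\ge0}(2x-c)_+=x$. Hence
$$\Phi(x)=x+\sum_v(\deg v-2)(x-f(v))_+-\sum\big[(x-a)_++(x-b)_+-(2x-a-b)_+\big],$$
where the last sum is over the edges already labelled, with parent index $a$ and child index $b$.

A bracket vanishes unless $x$ lies between $a$ and $b$, and is at most $|a-b|$. So the batches change $\Phi(x)$ by $O(\theta^2x\cdot\theta^2x/R)=O(\theta x^2/\Lambda)$.

Now consider the situation before the batches. The middle sum equals $-2x$ plus the sum of $(x-a)_+-(x-b)_+$ over all edges. Each slot below $x$, including the first $h$, then contributes 1. Thus $\Phi(x)=\sum\varphi_x(a,b)+O(x/\Lambda)$, summed over the edges not at slots. These include all breaks. Only $O_\zeta(x/\Lambda)$ terms matter, and replacing the index of each $v_t$ by $t/2$ changes each by $O(\theta x)$. This proves (5).

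### 3.4 The middle labels

Pair the wide vertices so that partners have the same parity of $u$. Greedily let each pair cover two consecutive dominoes in $[n-50M,n-40M]$. Partners receive indices of opposite parity. Now $|P|=|Y|=|Z|$.

Removing a *direct triple* $(p,y,z)$, meaning one with $p+y=z$, preserves both
$$I=\#\{p\in P:p\text{ even}\}-\#\{y\in Y:y\equiv e+1\},\qquad E=\sum P+\sum Y-\sum Z .$$
We have $E\equiv I\pmod2$. Both parities occur equally often in $P$ and in $Y$, up to $O(\zeta M)$, so $I=O(\zeta M)$. Also
$$2E=\sum_v\deg(v)f(v)-\binom{n-1}2=\sum_v(\deg v-2)f(v)+\frac n2+4\Sigma'+O(k^2).$$
Replacing $f(v_t)$ by $t/2$ changes the last sum by $O(\theta kn)$, and turns it into $-\Phi_0(n/2)-n/2+O(k)$. By (3) and the choice of $m$,
$$E=\Sigma+O(\zeta M^2). \tag{6}$$

The *last window* is $[a_*-3m,a_*-m)$ for slots and $[b_*-3m,b_*-m)$ for indices. Mark each integer in each of these *early* or *late* by a fair coin. The *middle* consists of the late elements, the slots and indices in the central blocks, and the dominoes $z\ge n-4m$.

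Pretend for a moment that no element of the middle is missing. Consider its direct triples in which exactly one of $p,y$ is central and
$$\big|\,|(p-a_*)-(y-b_*)|-2m\,\big|\le\zeta m.$$
With high probability every element has degree $(1+O(\zeta))\zeta m/2$, except for $O(\zeta m)$ boundary elements of smaller degree. Codegrees are at most 1. Apply the Molloy–Reed theorem and discard triples with missing elements. This covers all but $O(\zeta M)$ elements of the middle.

Cover each leftover slot or index by a direct triple with a partner in $[n/2-15M,n/2-10M]$. Cover each leftover domino $z=n-1-\delta$ using a spare label $u$ and the slot $u-\delta$. At most $G/5+O(\zeta M)$ choices of $u$ are unavailable, so this is possible.

We next make $I=E=0$. For even $\delta\ge2$, the spare label $u$ can also cover the domino $n-1-\delta$ from the slot $u+\delta-1$. This decreases $E$ by $2\delta-1$. It decreases $I$ by one if $u$ is odd, and increases $I$ by one if $u$ is even.

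Choose $g=3G/4+O(1)$ unused spare labels, with $I$ more odd than even ones and with $E+g\equiv0\pmod4$. We need even numbers $\delta$ with sum $(E+g)/2$. By (6), their required average lies in $[12M,15M]$. Choose them greedily, keeping the running total within $M$ of its target, and choose the last two together. Each choice has $\Omega(M)$ options, of which $O(\sigma M)$ are blocked. Use the remaining spare labels in direct triples with $\delta\in[5M,10M]$.

Now $I=E=0$, and the middle and all spare labels are used. Outside the middle we removed $O(\sigma M)$ elements, all within $O(M)$ of it. Each increment of $\Phi$ in this region is $O(\sigma M)$, so (5) holds up to the start of the last window.

### 3.5 The first window

**Lemma 9.** *Put $D=d^2+d$. The set $\{0,\dots,D+2d\}\setminus\{D\}$ can be partitioned into $d$ paths whose edge sums are the positive odd integers below $2D+2d$, each once. The pairs of ends are $\{D+r,D+2d+1-r\}$ for $1\le r\le d$.*

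*Proof.* For $0\le j<d$, traverse $[j(d+1),(j+1)d]$ in unit steps. Extend both ends by steps of $+(2d+1)$ until they reach $[D,D+2d]$.

Let $S=\bigcup_{j\ge0}[jd,j(d+1)]$ be the semigroup generated by $d$ and $d+1$. The interiors of our intervals are exactly its gaps. The least element of $S$ in a residue class modulo $2d+1$ is a multiple of $d$ or of $d+1$, as otherwise we could subtract $2d+1$. The $2d+1$ such multiples in $[0,D]$ are incongruent, so they are these least elements. This proves the partition statement.

The long edges have sums $2c+1$ with $c\in d+S$ and $c<D+d$. The unit edges supply exactly the $c\notin d+S$. Finally, the ends of each path have sum congruent to $d\equiv2D$ modulo $2d+1$. ∎

Orient these paths independently at random. For each arc $i\to j$, give slot $h+i$ the index $h+e+j$. These elements were untouched by the earlier steps.

Let $W_0$ be $h+[D,D+2d]$ for slots, shifted by $e$ for indices. Call its used elements early and the others late. Its centre is $x_0=2h-2d$, and its length is $M(x_0)+O(1)$. All slots and indices before $W_0$, and all dominoes below $2x_0+e$, are now used.

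Each path leaves one late slot and one late index. Their sum is the first unused domino. Cover that domino with one such pair.

### 3.6 Completing the labelling

Fill the space between $W_0$ and the last window $W_J$ with consecutive windows $W_j$, of centre $x_j$ and length $(1+O(\sigma))M(x_j)$. The lengths can be made to fit because there are $\Omega(\sqrt\Lambda)$ windows. The windows for slots and for indices agree, apart from shifts of relative size $O(\sigma)$ at the two ends. Mark the integers in the new windows early or late by fair coins.

*Cell* $j$, for $1\le j\le J$, contains the late elements of $W_{j-1}$, the early elements of $W_j$, and the dominoes in $[2x_{j-1},2x_j)$. Here $2x_J=n-4m$. Split each cell into two *parts*, indexed by $\pi\in\{0,1\}$. Part $\pi$ takes the slots $p\equiv\pi$, the indices $y\equiv e+1-\pi$, and a random half of the dominoes.

Translate and halve the coordinates, and negate the domino coordinate. Each part then differs in $O(\sigma N_j)$ elements from a $\frac12$-random system on $[-N_j,N_j]$, where $N_j=(\frac12+O(\sigma))M(x_j)$. In cell 1, the dependence from Lemma 9 is exactly of the permitted kind.

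Since $N_j=\Omega(\sqrt\Lambda+j)$, the failure probabilities have small sum. We may thus assume that all random choices, including those in Section 3.4, satisfy Corollary 5 in every part and the Chernoff estimates used below. It remains to make every part admissible with $O(\sigma N_j)$ changes.

First equalise the numbers of dominoes in the two parts of each cell, to within one. Then treat $j=1,\dots,J-1$ in turn. Consider all elements in cells up to $j$, together with the direct triples of Section 3.5.

For each $\pi$, the three counts are $(x_j-h)/2+O(\sigma N_j)$. Make them equal by moving $O(\sigma N_j)$ elements of $W_j$ between cells $j$ and $j+1$. By (5), these elements then satisfy
$$\sum(p-x_j)+\sum(y-x_j)-\sum(z-2x_j)=-\frac{\Phi(x_j)}2+2\cdot\frac{|W_j|^2}8+O(\sigma N_j^2)=O(\sigma N_j^2).$$
This discrepancy is even. For each $0<|r|\le N_j/4$, there are $\Omega(N_j)$ pairs in $W_j$ consisting of an early index $y$ and a late index $y+2r$. Exchanging $O(\sigma N_j)$ such pairs removes the discrepancy.

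Earlier parts are admissible, so the two parts of cell $j$ now have opposite even discrepancies, of size $O(\sigma N_j^2)$. Remove them in the same way by exchanging dominoes between the parts.

In cell $J$, we have $I=E=0$ and $|P|=|Y|=|Z|$. So it suffices to move and exchange dominoes between its two parts. Corollary 5 now gives a perfect matching in every part, which proves Proposition 7. ∎

## 4. Trees with many leaves

Together with Proposition 7, the next statement proves Theorem 1(b).

**Proposition 10.** *For each $\varepsilon>0$ there is $c>0$ such that every sufficiently large $n$-vertex tree with at least $\varepsilon n$ leaves and maximum degree $\Delta\le n^c$ is graceful.*

Fix
$$1/n\ll c\ll1/m\ll1/K\ll\eta\ll\nu\ll\rho\ll\varepsilon,$$
with $m$ even.

In a rooted tree, repeatedly cut off a lowest vertex with at least $k$ descendants, counting itself, together with those descendants. This partitions the tree into *$k$-parts*. Each has at most $\Delta k$ vertices, and all but one have at least $k$. Each branch at the root of a part has fewer than $k$ vertices.

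### 4.1 The largest differences

By averaging, some $n^{0.995}$-part $T_1$ has at least $n^{0.995}$ vertices, an $\varepsilon/2$ fraction or more of which are leaves of $T$. Root $T$ in $T_1$.

Among the $n^{0.002}$-parts of $T_1$ of full size, choose $n^{0.992}$ pairwise non-adjacent *pieces* in which this fraction is at least $\varepsilon/4$. If $T_1$ contains a vertex of even degree in $T$, fix one and discard any piece containing it.

Each piece contains an $m$-vertex path with 1000 *legs*: further edges attached at vertices of one parity among its first $m/100$ vertices. To see this, partition its edges into subtrees with between $b$ and $3b$ edges, where $b=2^{3000}/\varepsilon$. One subtree has at least $\varepsilon b/4$ leaves. Root the piece at a vertex at distance at least $m$ from this subtree, which exists because $c\ll1/m$. Descend in the subtree, always towards the most leaves. Passing $j$ side edges divides the number of leaves by at most $2^j$, so we pass at least 2000 side edges. Now walk back towards the root for $m$ vertices.

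Call the label $a$ the *left index* $a$, and the label $n-1-b$ the *right index* $b$. An edge joining them has *sum* $a+b$ and difference $n-1-(a+b)$.

We lay these paths one after another, with consecutive vertices on opposite sides. Keep pointers $a,b$, initially zero. A step covers the sum $z=a+b-1$ and then advances one pointer; the first step covers nothing.

To lay a vertex on the left, say, first step past any occupied left indices. Then put the vertex at $a$ and step. Unless it starts a path, its predecessor is at right index $b-1$, so their edge covers $z$. In every other step, cover $z$ by a *launch*: take an unused leg at a vertex of index $i$, and give its other end the index $z-i$ on the opposite side.

Put $t_j=2^j10^4m$. Phase $-1$ covers the sums below $t_0$ and uses legs of the first path. Phase $j\ge0$ covers $[t_j,2t_j)$.

- While $z<1.5t_j$, it uses legs of paths laid during $[0.11t_j,0.125t_j)$.
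- Afterwards it uses legs of paths laid during $[0.0625t_j,0.08t_j)$.

Lay these paths so that the legs are attached on the left for even $j$, and on the right for odd $j$. Within a phase, use legs in non-increasing order of $i$.

We check inductively that at most $3z/m$ launches occur before the sum $z$. This bound puts both pointers at $z/2+O(z/m)$ after the first path. Always $i\le z/8$, so a launch lands in $[7z/8,z]$, ahead of the pointers. Landings increase within each phase, and phases of the same parity have disjoint landing ranges. So there are no collisions.

An occupied index passed before $z$ was created before $2z/3$. The number of launches before $z$ is therefore at most $z/m+2z/m$, which closes the induction. Each supply range contains at least $0.01t_j/m$ paths, hence at least $10t_j/m$ legs, so legs never run out.

Choose $t=t_j$ in $[n^{0.99},2n^{0.99})$. The change of supply during phase $j$ leaves the indices $[1.447t,1.458t]$ free of landings from every phase. Stop when the first path is completed after $z=2.9t$. Both pointers are then $1.45t+O(t/m)$. Cover the next $x_0=\lceil t/m\rceil$ sums by launches, without moving the pointers.

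All labels outside $J=[a,n-1-b]$, and all differences above $n'=|J|$, are now used. Assign *positions* in $[0,n')$ as follows:

- the label $a+i$ in the left half of $J$ has position $2i$;
- the label $n-1-b-i$ in the right half has position $2i+1$;
- the difference $\delta$ has position $n'-\delta$.

Labels at positions $u,v$ of opposite parity have their difference at position $(u+v+1)/2$. All differences at positions below $x_0$ are used. Only $O(t/m)$ labels of $J$ are used, and their positions are at least $t/100$.

### 4.2 Absorbers and parity

Use single edges from new pieces to cover all differences up to $n^{0.6}$, with labels in $[0.4n,0.6n]$.

An unlabelled leaf whose neighbour has label $p$ is a *port at $p$*. Let $o$ be an integer nearest the centre of $J$, and put $N=\lceil n'/4+n^{0.6}\rceil$. Encode a port $p$, a label $y$ and a difference $\delta$ by
$$(p-o+N,\ o-y,\ \delta-N)\quad\text{or}\quad(o-p+N,\ y-o,\ \delta-N).$$
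We call these *left* and *right* coordinates. Triples correspond to $y-p=\delta$ and $p-y=\delta$ respectively.

Apply Lemma 4 in each coordinate system, with $d=1/K$ and $Q=N$. The permitted dependence lets us keep the labels of the first two classes disjoint. Avoid everything used earlier, and all labels outside $[\varepsilon'n,(1-\varepsilon')n]$ for a small $\varepsilon'(K)>0$. Realise each first-class element as a port in a new piece, and set aside the absorbers' labels and differences. By Chernoff's inequality, we may assume that each interval of length $\lambda=n^{0.98}$ contains $O(\lambda/K)$ of these differences.

Label the rest of $T_1$, except these ports, greedily in $[0.4n,0.6n]$. Fix a partition of the differences into intervals of length $\lambda$, and stop using an interval once $\lambda/K$ of its differences have been used in this step. Each vertex has only $O(K\Delta|T_1|)=o(n)$ forbidden labels.

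We will ensure that
$$\text{the labels of the even-degree vertices have even sum.} \tag{7}$$
If such vertices exist and all lie in $T_1$, label the fixed one last and choose its parity. If some lie outside $T_1$, we achieve (7) in Section 4.4.

Call every label and difference used or set aside so far *spent*. This subsection spent $o(n)$ of them, all at positions $\Omega_K(n)$.

### 4.3 A random template

Call the $K$-parts of the components of $T-T_1$ *bushes*. There are at most $2n/K$. Order their vertices with parents first and each bush consecutive. Set aside the bushes adjacent to $T_1$, and the bush containing the last even-degree vertex, if there is one. These have $o(n)$ vertices.

In every other bush, classify the branches at the root up to rooted isomorphism, with the leaves of $T$ distinguished. Discard at most an $\eta$ fraction of each class, so that its size becomes zero or some $\lceil(1+\eta)^i\rceil$. There are only $(\log n)^{O_K(1)}$ types of trimmed bush.

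Put $r=\lfloor n^{1-2c}\rfloor$. Set aside fewer than $r$ bushes of each type, losing $o(n)$ vertices, so that the rest form $r$ copies of one forest. This forest has $(1-O(\eta))n/r$ vertices and at least $\varepsilon n/(2r)$ distinguished leaves. Delete $\lfloor\rho n/r\rfloor$ of these leaves, which are to become ports, and call the result $F$. Each component of $F$ has $r$ assigned bushes.

Choose an odd $s$ between $(1+\eta)|F|$ and $(1+2\eta)|F|$. Extend $F$ to a tree and apply the rainbow tree theorem to the sum colouring of $\mathbb Z_s$. We obtain an injection $\psi:V(F)\to\mathbb Z_s$ with distinct edge sums. Lift $\psi$ to $[0,2s)$ so that neighbours have opposite parity.

Let $\ell$ be a multiple of $2s$ near $\sqrt n$. Cut the positions into *chunks* of length $\ell$, leaving fewer than $\ell$ over at the end. Give the chunks independent types.

- Chunks meeting $[0,x_0)$ are *reserve*. Any other chunk is reserve with probability $\nu$.
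- A chunk beyond position $n'/2$ is *left pool* with probability $\rho-\rho^{3/2}$, *right pool* with the same probability, and *flexible pool* with probability $2\rho^{3/2}$.
- All remaining chunks are *full*.

Labels and differences inherit the type of their position.

In each full chunk, choose a uniform shift $\xi$ modulo $\ell$. For each component $C$ of $F$ and each $0\le i<\ell/s$, define a *site* for $C$ by placing $v$ at offset $\psi(v)+si+\xi\pmod\ell$ in the chunk. We never use the $O(1)$ sites per component and chunk that wrap around. The other sites have distinct labels and, since $s$ is odd, distinct differences. They cover all but an $O(\eta)$ fraction of the chunk's labels and differences.

Each chunk independently contributes $O(\sqrt n)$ elements. By Hoeffding's inequality, with high probability the following are uniform with their expected densities, even with error $n^{0.76}$:

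- the labels and the differences of each type;
- the root labels of the sites for each $C$;
- the multiset of ports that all the sites would create.

Outside the initial reserve chunks, the ports have piecewise constant density $\rho+O(\rho^2)$. By McDiarmid's inequality, each count of pairs with a prescribed sum or difference used below is within $n^{0.8}$ of its mean. In computing such a mean, elements in different chunks are independent.

A vertex or port of a site is *spoiled* if it, or an ancestor in its site, would use a spent label or a spent difference to its parent. There are at most $K+1$ such ancestors, each placed uniformly in the chunk. So the expected number spoiled by Section 4.1 is $O(Kt/m)$, and by Section 4.2 is $o(n)$. By Markov's inequality, we may also assume that at most $\eta x$ are spoiled at positions below $x$, for every $x$. Fix such a template.

### 4.4 Placing the bushes

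Divide the labels in the non-initial chunks into intervals $I$ of length between $\lambda$ and $2\lambda$, each with constant probability of being full. Let $n_I$ be the expected number of sites of a given component rooted in $I$. Then $\sum_In_I=(1-\Theta(\nu))r$.

Process the bushes in order. A bush assigned to $C$ chooses the interval $I$ with probability $(1-\eta)n_I/r$, and otherwise chooses none. If possible, it takes an unused site for $C$, rooted in its chosen interval, for which the edge to its parent gets an unused, unspent reserve difference. Its unspoiled vertices receive their site labels. Its unspoiled ports remain unlabelled and are called *live*.

Label every other vertex, including those of bushes without sites, greedily when its turn comes. Use a left-pool label and a left-pool difference. For any parent label there are initially $\Omega(\rho^2n)$ choices of each parity. So this works as long as $O(\nu n)$ vertices are labelled greedily, and we can enforce (7).

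We verify this bound at any stage of the process. By Chernoff's inequality, with high probability:

- each pair $(C,I)$ is chosen between $(1-2\eta)n_I$ and $(1-2\eta/3)n_I$ times in total;
- each interval of length $\lambda$ receives $O(\lambda/K)$ reserve differences on parent edges.

The second statement holds because, whatever its parent label, a bush can hit that interval with probability only $O(\lambda/n)$.

Fix $C$ and $I$. Apply Lemma 6 to the site roots in $I$ and the signed reserve differences. For all but $n^{0.7}$ parent labels, the number of suitable sites still available is at least
$$\nu\eta n_I/2-O(n_I/K)-n^{0.96}>0.$$
So at most $\Delta n^{0.7}$ bushes choosing $(C,I)$ have failed to find a site. Failed bushes contain at most $n^{0.8}$ vertices in total, and only $O(\nu n)$ vertices are labelled greedily.

Now only ports are unlabelled. Moreover, for every $x\ge x_0$:

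$(*)$ *At positions below $x$, only $O(\eta x)$ labels and differences of full chunks are unused, and only $O(\eta x)$ ports of sites are not live.*

### 4.5 Using everything outside the pools

A *move* gives an available label to a live port, creating an available difference. We make moves in two rounds. In each round we specify *demands*, which must be used, and the moves allowed for each demand.

*Round 1.* The demands are the available differences at positions up to $n'/2$.

The $O(\nu x_0)$ demands at positions below $4x_0$ form one group. They may use the labels in the left half of $J$ at positions below $x_0/2$. For this group put $x=x_0$.

For $x=4(1.1)^ix_0\le n'/2$, there are at most $(0.1\nu+O(\eta))x$ demands at positions in $[x,1.1x)$. Split them equally into two groups. One may use the reserve labels at positions in $[1.5x,1.65x)$ in the left half of $J$, and the other those in the right half.

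In every case the port lies in the opposite half, at a position between $1.3x_0$ and $8x$. The groups have disjoint label sets, and at least a quarter of each set always remains available.

Take a maximum collection of disjoint allowed moves. Then:

1. Every demand had $\Omega(\rho\nu x)$ allowed moves at the start of the round. This follows from the pair counts, taken with spent labels excluded, and from $(*)$.
2. All but $n^{0.7}$ demands in each group have $\Omega(\rho\nu x)$ allowed moves whose label and port are still available. This follows from Lemma 6, since only $O(\nu x)$ ports in the relevant range are used or not live.

There are $O(\log n)$ groups. For a fixed demand, a label occurs in at most $\Delta$ allowed moves, and a port in at most one.

Suppose a demand is uncovered. By statement 1, it has a move that conflicts with no chosen move of an exceptional demand from statement 2. Make this move, displacing at most two demands, and cover them again using statement 2. This contradicts maximality.

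*Round 2.* The demands are all remaining available labels and differences outside the pools. There are $O(\nu n)$ of them.

- A label may use a right-pool difference in $[n/8,n/4]$, with the port lying in the direction of $o$.
- A difference $\delta$ may use a right-pool label $y\in[0.3n,0.4n]$ and a port at $y+\delta$.

Here $n^{0.6}<\delta\le n'/2$. So for each demand, the two other elements of a move lie in different chunks for all but $O(\ell)$ choices. The right pool is untouched apart from spent elements, and only $O(\nu n)$ ports are used or not live. Thus both statements above hold with $\Omega(\rho^2n)$ moves, and the same argument covers every demand.

### 4.6 The final two matchings

Outside the absorbers, there remain pool labels $Y$, pool differences $Z$, and ports. Let $P_L$ be the ports below $o$ and $P_R$ the others. We have $|Y|=|Z|=|P_L|+|P_R|$. From now on, measure labels relative to $o$.

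We seek $Y_L\subseteq Y$ and $Z_L\subseteq Z$, both of size $|P_L|$, with
$$\sum Y_L=\tfrac12\Big(\sum Y+\sum Z+\sum P_L-\sum P_R\Big),\qquad \sum Z_L=\sum Y_L-\sum P_L. \tag{8}$$
These conditions say that $(P_L,Y_L,Z_L)$ is admissible in left coordinates and that its complement is admissible in right coordinates.

The first right-hand side is an integer. Indeed, match each absorber internally, and assign $Y$ to the ports arbitrarily. By (7), the sum of all edge differences is congruent to $\binom n2$ modulo 2. This says that $\sum Y+\sum P_L+\sum P_R\equiv\sum Z$.

Put the remaining left-pool elements into $Y_L,Z_L$, and the right-pool elements into their complements. The required size is $\rho n/2+O(\rho^2n)$. The required sums are $O(\rho^2n^2)$ and $\rho n^2/8+O(\rho^2n^2)$. So from each of the two flexible sets we must choose half its elements, up to $O(\rho^2n)$, with half its sum, up to $O(\rho^2n^2)$.

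Every such size and sum can be attained. Each distance up to $n/4$ occurs $\Omega(\rho^3n)$ times in a flexible set. Set aside ten disjoint pairs at each distance $2^j\le n/4$. Choosing one element from each pair gives every sum in an interval longer than $n$. Among the other elements, pass from the lowest subset of the required size to the highest by single exchanges. Each exchange changes the sum by less than $n$, and the sums extend $\Omega(\rho^{3/2}n^2)$ to both sides of the target. Hence (8) can be satisfied.

The left and flexible pools together are uniform with density $d=\rho+\rho^{3/2}$. Pad the template's ports below $o$ with a random set, so that they too are uniform with density $d$. Then $(P_L,Y_L,Z_L)$ arises from a uniform system on $[-N,N]$ by $O(\rho^{3/2}n)\le\varepsilon_0dN$ deletions.

Lemma 3 covers all but $N^{0.96}$ of its elements, and the left absorber covers the rest. The same argument applies on the right. Every label and every difference is now used exactly once. This proves Proposition 10 and Theorem 1. ∎
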